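\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Imaginary geometry as a limit of ordinary flow lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two trees which are mated to form a space-filling SLE consist of flow lines of the formal vector field $e^{ih/\chi}$, where $h$ is a Gaussian free field. These flow lines are defined indirectly, by coupling $h$ with SLE. Miller and Sheffield conjectured that they are limits of the ordinary flow lines of piecewise linear approximations of $h$. We prove this for the whole-plane field and every $\chi>0$, on the triangular and square lattices and also for mollified fields. In particular, for every $\kappa'>4$ the branches of the two trees of space-filling SLE$_{\kappa'}$ are scaling limits of curves read locally from the discrete Gaussian free field.
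\end{abstract}
\tableofcontents

\section{Introduction}

The Schramm-Loewner evolution (SLE) was introduced in \cite{Sch} to describe scaling limits of planar lattice models. For $\kappa'>4$, whole-plane space-filling SLE$_{\kappa'}$ is a curve which runs between two trees in the plane \cite{IG4}. Holden and Sun \cite{HS} studied this pair of trees in Euclidean geometry. They proved that the two contour functions determine the curve up to rotation. For $\kappa'=8$ they also proved, building on \cite{LSW}, that the whole structure is the scaling limit of the uniform spanning tree. For $\kappa'>8$ the lattice models they discuss, such as the six-vertex model \cite{KMSW}, are only conjectured to produce these trees.

The branches of the trees are flow lines of a Gaussian free field (GFF). Fix
\[
\kappa=\frac{16}{\kappa'}\in(0,4),\qquad \chi=\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2,\qquad \lambda=\frac\pi{\sqrt\kappa},
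\]
and let $h$ be a whole-plane GFF modulo $2\pi\chi$. The flow line $\eta^\alpha_z$ from $z$ with angle $\alpha$ is a whole-plane SLE$_\kappa(2-\kappa)$, which one thinks of as an integral curve of $ie^{i(h/\chi+\alpha)}$. (The factor $i$ makes angle zero point north.) Since $h$ is not a function, its construction involves no differential equation. One samples an SLE, samples a field with prescribed values along it, and proves that the curve is determined by the field \cite{She,Dub,IG1,IG4}.

Miller and Sheffield conjectured that the same curves appear in the limit if one projects $h$ onto piecewise linear functions and solves the equation \cite[Section 1.2]{IG1}, \cite[Figure 1.1]{IG4}. The pictures in their papers are drawn in this way. We consider the following approximations $h_\eps$ of $h$.
\begin{itemize}
\item[(a)] $h_\eps=h*\eps^{-2}\varrho(\cdot/\eps)$, where $\varrho$ is a smooth, radial, compactly supported probability density.
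\item[(b)] $h_\eps$ is the projection of $h$, for the Dirichlet inner product, onto the functions which are affine on each triangle of $\eps\Lambda$. Here $\Lambda$ is the equilateral triangular lattice, or the square lattice with all squares cut along parallel diagonals. The additive constant is chosen so that $h_\eps$ and $h$ have the same integral against a fixed test function of mass one.
\end{itemize}
In case (b), $h_\eps$ is the linear interpolation of a discrete GFF. Let $\gamma=\gamma^\alpha_{z,\eps}$ be the solution of
\begin{equation}\label{eq:ode}
\gamma'(t)=i\,e^{i(h_\eps(\gamma(t))/\chi+\alpha)},\qquad t\ge0,\qquad \gamma(0)=z.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\kappa\in(0,4)$, and let $h_\eps$ be as in (a) or (b). For every $z\in\C$ and $\alpha\in\R$, the curve $\gamma^\alpha_{z,\eps}$ converges in probability to $\eta^\alpha_z$ as $\eps\to0$. The convergence is uniform in the spherical metric, modulo reparametrization.
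\end{theorem}

The left and right frontiers of space-filling SLE stopped at $z$ are the flow lines from $z$ with angles $\pm\pi/2$. The following is therefore immediate.

\begin{corollary}
Let $\kappa'>4$ and $z_1,\dots,z_k\in\C$. The curves $\gamma^{\pm\pi/2}_{z_j,\eps}$, $1\le j\le k$, converge jointly in probability to the branches from $z_1,\dots,z_k$ of the tree and the dual tree of the space-filling SLE$_{\kappa'}$ generated by $h$.
\end{corollary}

\begin{remark}
We treat the whole-plane field only, so flow lines started on the boundary of a domain are not covered. We do not prove convergence of rescaled arc length, which would be needed for convergence of the contour functions of \cite{HS}.
\end{remark}

The closest earlier result is the theorem of Schramm and Sheffield that level lines of the discrete GFF converge to SLE$_4$ \cite{SS09,SS13}. This is the case $\chi=0$; see \cite{Mil,OAI} for non-Gaussian versions. Their proof identifies the conditional mean of the field next to the discrete curve. For $\kappa=2$, Berestycki, Laslier and Ray \cite{BLR} go in the direction opposite to ours, and deduce convergence of the winding field from convergence of the spanning tree. We know of no earlier convergence result for \eqref{eq:ode} with $\chi>0$.

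Our proof never conditions on a solution of \eqref{eq:ode}. We condition on a continuum flow line instead, and ask whether a solution whose angle is smaller by $\theta$ can escape from its left side. This is impossible if a certain boundary arm exponent is larger than one. We show that if escape is impossible at smaller scales, then at the next scale the exponent is at least $1+c$. The $1$ comes from a martingale. The gain $c$ comes from reflection symmetry, and is uniform for $\theta$ bounded away from zero. The surplus lets us decrease $\theta$ by a fixed amount, so an estimate which is trivial for very large $\theta$ at the microscopic scale improves to any $\theta>0$ at large scales. The plan of improving an a priori comparison is inspired by the work of Gwynne and Miller on the LQG metric \cite{GM}, and the gain is in the spirit of the strict inequalities of Aizenman and Grimmett \cite{AG}.

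Section \ref{sec:ig} contains background, and Section \ref{sec:det} contains deterministic lemmas. In Section \ref{sec:arm} we prove the arm estimate, assuming one proposition whose proof is postponed to Section \ref{sec:key}. Theorem \ref{thm:main} is deduced in Section \ref{sec:conv}.

\subsection{Notation}
We write $B_r(z)$ for the open disk and $\HH$ for the upper half-plane. For $x\in\R$ we put $\A_x(r,R)=\{u\in\HH: r\le|u-x|\le R\}$. The \emph{direction} of a vector $v$ is $\arg(v/i)$, so north is $0$ and east is $-\pi/2$. An \emph{arc} is an oriented simple curve. Closeness of curves always refers to the uniform distance modulo reparametrization. The term \emph{flow line} is reserved from now on for the curves of imaginary geometry.

\section{Imaginary geometry and regularized fields}\label{sec:ig}

\subsection{Framings}
We keep track of winding by means of chords, as in Hopf's proof of the Umlaufsatz. A \emph{framing} of an arc $\gamma$ is a continuous real-valued choice of the direction of $\gamma(t)-\gamma(s)$ for $s<t$. It is determined by its value on one chord. If $\gamma$ is piecewise $C^1$, a framing gives a real-valued direction $w_\gamma$ to each one-sided tangent. A conformal map $\varphi$ of a simply connected domain, with a branch of $\arg\varphi'$, transports framings by adding $\arg\frac{\varphi(u')-\varphi(u)}{u'-u}$.

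An arc in $\overline\HH$ which starts on $\R$ has a \emph{standard} framing, in which the chords from its starting point have directions in $[-\pi/2,\pi/2]$. For an arc which ends on $\R$, the standard framing gives the chords to its endpoint directions in $[-3\pi/2,-\pi/2]$. The two conventions agree for a crosscut of $\HH$ running from left to right. A \emph{vertical crossing} of a rectangle is an arc in it from bottom to top, framed so that the chord between its endpoints has direction in $(-\pi/2,\pi/2)$. A \emph{horizontal crossing} runs from left to right, and this direction is in $(-\pi,0)$.

We use the following principle.
\begin{itemize}
\item[(P)] For arcs which join two given disjoint boundary arcs of a simply connected domain, the framing at one end determines the framing at the other, in a way which does not depend on the arc.
\end{itemize}
By conformal transport it is enough to see this in a disk. There the chords at an endpoint stay in a half-plane, and one of them joins the two endpoints.

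For example, suppose that two arcs from $\R$ have a common final part, whose endpoint can be joined to $\infty$ in $\HH$ avoiding both arcs. Then their standard framings agree on the common part. Similarly, if $K$ is a bounded hull and $f:\HH\to\HH\setminus K$ fixes $\infty$, with $\arg f'(\infty)=0$, then $f$ preserves standard framings.

\subsection{Flow lines}
The GFF is normalized to have covariance $-\log|z-z'|+O(1)$. Under a conformal map $\varphi$ a field $g$ is always transformed into $g\circ\varphi-\chi\arg\varphi'$. A flow line of $g$ with angle $\alpha$ is a flow line of $g+\chi\alpha$ with angle zero. The mirror image of this line is a flow line of $-g(-\bar z)$ with angle $-\alpha$. Flow lines are local sets and are locally determined by the field. We need the following facts.

\begin{itemize}
\item[(F1)] (\cite[Theorems 1.1--1.3]{IG1}, \cite[Lemma 2.1]{MW}.) Let $g$ be a GFF on $\HH$ with piecewise constant boundary data $b$. The flow line of angle $\alpha$ from $x\in\R$ is an SLE$_\kappa(\underline\rho)$. The total weight of the force points between $x$ and $u$ is $\pm(b(u)+\chi\alpha)/\lambda-1$, with the sign of $u-x$. The line does not hit intervals where this total is at least $\kappa/2-2$. It can hit intervals where the total is in $(\kappa/2-4,\kappa/2-2)$, and it stops on reaching a total of at most $-2$. Given the line up to a stopping time, the remaining field, transformed to $\HH$ with $\arg f'(\infty)=0$, is a GFF. Its boundary data are $-\lambda-\chi\alpha$ on the left side of the line and $\lambda-\chi\alpha$ on the right side, and are unchanged elsewhere.

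\item[(F2)] (\cite[Section 1.2]{IG4}.) Flow lines from interior points have boundary data of the same form, for a branch of the argument selected by the field. Thus each arc of a flow line has a \emph{natural framing}. To obtain it, map a real interval onto part of its left side, choose the branch for which the boundary value is $-\lambda-\chi\alpha$, and transport the constant framing $-\pi/2$. The right side gives the same framing. For a line started on $\R$ it is the standard one.

Suppose that one line hits another, and that their natural framings extend to a framing of the arc which follows the first and then the second. If the angles are equal, the lines merge. If the first arrives from the left and its angle is smaller by an amount in $(0,\pi)$, it crosses.

In the whole plane, two lines of equal angle merge a.s. By scaling, they merge close to their starting points with high probability when these points are close. The line $\eta_z^\alpha$ is transient, and can touch itself only after winding around $z$, so its lift by $\log(\cdot-z)$ is simple.

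\item[(F3)] (\cite[Section 3]{IG1}.) Suppose that the domains and boundary data of two GFFs agree in a neighborhood of a compact set. Then their laws near that set are mutually absolutely continuous. Adding a small constant changes the law on a compact subset of the domain by a small amount in total variation.

\item[(F4)] (\cite[Lemmas 2.3 and 2.5]{MW}, \cite[Section 3]{IG4}, together with (F3).) Condition on finitely many stopped flow lines, and on the field in a closed set not containing their tips. With positive probability a given line continues as closely as we like along any given arc in the unexplored region. If the arc ends at a boundary segment or flow line which can be hit with the resulting framing, the line hits it near that point with positive probability. The same holds for a new line from an interior point. Its natural framing can also be prescribed, since adding $2\pi\chi$ near a line does not change it.
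\end{itemize}

The GFF on $\HH$ with constant boundary value $-\lambda$ is called the \emph{flat field}. It describes the field on the left side of a flow line of angle zero.

\subsection{Gaussian lemmas}
Say that jointly Gaussian families are \emph{$q$-independent} if $\Var(\sum_jX_j)\le q\sum_j\Var X_j$ whenever $X_j$ is a linear functional of the $j$th family. By \cite[Theorem 1]{CDP}, events $E_j$ depending on the respective families then satisfy
\begin{equation}\label{eq:holder}
\P\Big[\bigcap_jE_j\Big]\le\prod_j\P[E_j]^{1/q}.
\end{equation}
With part (i) of the next lemma, this is a form of the checkerboard estimate of \cite{GRS}.

\begin{lemma}\label{lem:gauss}
Let $g$ be a GFF on $\HH$ with deterministic boundary data.
\begin{itemize}
\item[(i)] The restrictions of $g$ to half-annuli $\A_x(r_j,R_j)$ with $r_{j+1}\ge bR_j$, $b>1$, are $\frac{b+1}{b-1}$-independent.
\item[(ii)] Let $J\subset\R$ be a compact interval and $V$ a neighborhood of $J$ in $\overline\HH$. The maximal correlation between functions of $g|_{J\times(0,y)}$ and functions of $g|_{\HH\setminus V}$ tends to zero as $y\to0$. In particular, the germ $\sigma$-algebra of $g$ at a boundary point is trivial.
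\end{itemize}
\end{lemma}
\begin{proof}
In the coordinates $u=x+e^{t+i\phi}$ the centered field is $\sum_{k\ge1}X_k(t)\sin k\phi$, where the $X_k$ are independent stationary Ornstein-Uhlenbeck processes of rate $k$. Hence linear functionals of the $i$th and $j$th restrictions have correlation at most $b^{-|i-j|}$. This gives (i).

For (ii) it is enough to treat linear functionals, since the families are Gaussian. A functional of $g|_{\HH\setminus V}$ has the form $(g,f)_\nabla$, where $f$ is harmonic in $V$ and vanishes on $\R$. By reflection, $|\nabla f|\le C\|f\|_\nabla$ near $J$. Cutting $f$ off at distance $y$ from $J\times(0,y)$ gives a function of Dirichlet norm at most $C\sqrt y\,\|f\|_\nabla$ which agrees with $f$ on $J\times(0,y)$. The correlation is therefore at most $C\sqrt y$.
\end{proof}

\subsection{Regularizations}
We work at $\eps=1$. A \emph{regularization} $\cR$ is either $\cR g=g*\varrho$, or the linear interpolation of the values of $g*\varrho+N$ at the vertices of $\Lambda$. Here $N$ is a centered stationary Gaussian field on $\Lambda$ with the symmetries of $\Lambda$, independent of everything else. In the first case we put $N=0$. After a rotation we may assume that $\Lambda$ is symmetric under $z\mapsto-\bar z$.

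The value $\cR g(z)$ depends on $g$ only in a disk $B_{r_0}(z)$ of fixed radius. It is increasing in $g$, and $\cR(g+c)=\cR g+c$. We call $\cR$ \emph{$q$-separated} if there is a distance beyond which the restrictions of $N$ to any mutually distant sets are $q$-independent.

\begin{lemma}\label{lem:dgff}
In case (b), for every $q>1$ there is a $q$-separated regularization such that $\cR[h(\eps\,\cdot)](\cdot/\eps)$ has the law of $h_\eps$ and converges to $h$ in probability as a distribution.
\end{lemma}
\begin{proof}
The discrete GFF has spectral density $2\pi/\omega$ on the Brillouin zone. For the square lattice $\omega(k)=2\sum_{j=1}^2(1-\cos k\cdot e_j)$, and for the triangular lattice $\omega(k)=\frac43\sum_{j=1}^3(1-\cos k\cdot e_j)$, where the $e_j$ are unit vectors along the axes. In both cases $1/\omega-|k|^{-2}$ is bounded above and below by positive constants. Subtracting the spectral density of $(h*\varrho)|_\Lambda$ leaves $2\pi$ times
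\[
f(k)=\Big(\frac1{\omega(k)}-\frac1{|k|^2}\Big)+\frac{1-|\widehat\varrho(k)|^2}{|k|^2}-\sum_{m\ne0}\frac{|\widehat\varrho(k+m)|^2}{|k+m|^2},
\]
where $m$ runs over the reciprocal lattice.

Now dilate $\varrho$. The sum tends to zero uniformly. The middle term is continuous and nonnegative, and its value at $0$ tends to infinity. So $f$ is bounded below and continuous away from $0$, and the ratio of its upper and lower limits at $0$ is as close to one as we like. Hence $P\le f\le qP$ for some positive trigonometric polynomial $P$.

Let $N$ have spectral density $2\pi f$. A field with spectral density $P$ has finite range, so $\cR$ is $q$-separated. The two laws in the statement agree modulo constants, and both are invariant under adding constants, so they agree modulo $2\pi\chi$. Since $f$ is bounded, $N(\cdot/\eps)\to0$ as a distribution.
\end{proof}

\section{Subsolutions and supersolutions}\label{sec:det}
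In this section $\Theta$ is a locally Lipschitz real function. A framed piecewise $C^1$ arc is a \emph{subsolution} for $\Theta$ if $w<\Theta$ along it, and a \emph{supersolution} if $w>\Theta$. A \emph{solution} is an integral curve of $ie^{i\Theta}$. By the Poincar\'e-Bendixson theorem, solutions in a closed Jordan domain are simple and reach its boundary.

\begin{lemma}\label{lem:compare}
Let $\Gamma$ be a left-to-right crosscut of $\HH$. Let $\gamma$ be an arc which starts at a point of $\R$ separated from $\infty$ by $\Gamma$, and whose endpoint can be joined to $\infty$ avoiding $\gamma\cup\Gamma$. Suppose that both are piecewise $C^1$ in $\HH$ and have standard framings. Then the forward tangents at the last point $u$ of $\gamma$ on $\Gamma$ satisfy $w_\gamma\ge w_\Gamma$.
\end{lemma}
\begin{proof}
Follow $\Gamma$ up to $u$ and then follow $\gamma$. By (P), the standard framing of this arc agrees with that of $\gamma$ after $u$. So $\gamma$ and $\Gamma$ are two continuations of the same framed arc, and $\gamma$ is the one on the left.
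\end{proof}

Consider a Jordan domain $\Omega$ with piecewise $C^1$ boundary, divided into a bottom, a left side, a top and a right side. Orient the two sides away from the bottom. Framings of the sides \emph{match} if they extend along the bottom to a smooth point $o$ of it, where $w_{\rm left}-w_{\rm right}=\pi$.

\begin{lemma}\label{lem:trap}
Suppose that the left side is a supersolution and the right side a subsolution, with matching framings. Then $\overline\Omega$ contains a solution which starts in any prescribed neighborhood of the bottom and ends on the top.
\end{lemma}
\begin{proof}
Inside the neighborhood, lower $\Theta$ to the left of $o$ and raise it to the right of $o$. We do this so that the extended sides satisfy the same inequalities and $\Theta(o)$ is the average of their directions at $o$. The solution $\gamma$ from $o$ enters $\Omega$. Suppose that it first returns to $\partial\Omega$ on the extended left side. The two curves then bound a Jordan domain whose angle at $o$ is $w_{\rm left}-w_\gamma$. By the Umlaufsatz, its angle at the other corner is $w_\gamma-w_{\rm left}$. This is negative, a contradiction. The right side is excluded in the same way. Now take the part of $\gamma$ after its last visit to the region where $\Theta$ was changed.
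\end{proof}

\begin{lemma}\label{lem:dual}
Let $\Theta$ be defined on $[0,a]\times[0,b]$, and let $\delta>0$ be small. Either $[0,a]\times[\delta,b]$ has a vertical crossing with $w\le\Theta$, or $[\delta,a]\times[0,b]$ has a horizontal crossing with $w\ge\Theta$.
\end{lemma}
\begin{proof}
Cut off a tiny corner at $0$ and regard the cut as the bottom. Lower $\Theta$ within distance $\delta$ of the left edge, so that this edge, with $w=0$, is a supersolution. Raise $\Theta$ within distance $\delta$ of the lower edge, so that this edge, with $w=-\pi/2$, is a subsolution. The proof of Lemma \ref{lem:trap} gives a solution for the modified function from the cut to the upper or right edge. In the first case take its part after the last visit to height $\delta$. In the second case take its part after the last visit to abscissa $\delta$. By (P), these parts have the framings required of a crossing.
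\end{proof}

The \emph{angle} of a piecewise $C^1$ curve is the direction of its tangent minus $\Theta$, modulo $2\pi$.

\begin{lemma}\label{lem:once}
Let $\Theta$ be defined on $\C$. No piecewise $C^1$ Jordan curve has all its angles in an open interval of length $\pi$. Consequently, if two $C^1$ curves have their angles in disjoint subintervals of such an interval, they are simple and meet at most once.
\end{lemma}
\begin{proof}
By the Umlaufsatz, the angle changes by $\pm2\pi$ around a Jordan curve. Two intersections would produce a Jordan curve made of one piece of each curve. Whether or not one piece is reversed, its angles lie in an open interval of length $\pi$.
\end{proof}

\section{The boundary arm estimate}\label{sec:arm}
Let $\varphi:\HH\to\C$ be injective and conformal, and put $\delta_\varphi(u)=\dist(\varphi(u),\partial\varphi(\HH))$. By Koebe's theorem $\delta_\varphi(u)$ is comparable to $|\varphi'(u)|\Im u$. For a field $g$ on $\HH$ define, on $\{\delta_\varphi>r_0\}$,
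\[
\Theta_\varphi=\chi^{-1}\,\cR\big[(g+\chi\arg\varphi')\circ\varphi^{-1}\big]\circ\varphi-\arg\varphi'.
\]
This is the direction field of \eqref{eq:ode} in $\varphi(\HH)$, with $\alpha=0$ and $\eps=1$, pulled back to $\HH$. In this section $g$ is the flat field.

A \emph{$\theta$-arm} across $\A_x(r,R)$ is an arc through this half-annulus, from the inner to the outer semicircle, which is a subsolution for $\Theta_\varphi-\theta$. It is framed by preceding it with the segment from $x$ and taking the standard framing. By (P), an arm contains an arm across each smaller concentric half-annulus, namely its first crossing.

\begin{theorem}\label{thm:arm}
For each $\theta_0>0$ there are $c>0$ and $q>1$, depending only on $\theta_0$ and $\kappa$, with the following property. If $\cR$ is $q$-separated, there are $C_0,L<\infty$ such that for all $\varphi$, all $x\in\R$ and all $r<R$,
\[
\P\big[\text{there is a $\theta_0$-arm across $\A_x(r,R)$ inside }\{\delta_\varphi\ge L\}\big]\le C_0(r/R)^{1+c}.
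\]
\end{theorem}

Given $c$ and $C_0$, let $\mathbf A(\theta;L,S)$ be the statement that this bound holds, for all $\varphi,x,r,R$, for $\theta$-arms inside $\{L\le\delta_\varphi\le S\}$. The following proposition is proved in Section \ref{sec:key}.

\begin{proposition}\label{prop:key}
For each $\theta_0>0$ there are $c\in(0,1)$ and $C_1<\infty$, depending only on $\theta_0$ and $\kappa$, with the following property. Let $\cR$ be $2$-separated, and let $s_n\to\infty$, $L_n=o(s_n)$ and $\theta_n\ge\theta_0$. Suppose that $\mathbf A(\theta_n;L_n,as_n)$ holds for all large $n$, with some fixed $a,C_0>0$. Let $|\varphi_n'(i)|=s_n$. Then for all $M>1$ and $d>0$,
\[
\limsup_{n\to\infty}\P\big[\text{for $\varphi_n$ there is a $(\theta_n-\tfrac1n)$-arm across $\A_0(1,M)$ inside }\{\Im u\ge d\}\big]\le C_1M^{-1-4c}.
\]
\end{proposition}

We fix constants in the following order. Take $c$ and $C_1$ from Proposition \ref{prop:key}. Put $q=(1+3c)/(1+2c)$, and choose $b>1$ with $(b+1)/(b-1)\le q$. Choose $M\ge2$ so large that
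\begin{equation}\label{eq:M}
C_1M^{-c}<1,\qquad (2M^{-1-3c})^{1/q}\le(16bM)^{-1-c}.
\end{equation}
Put $C_0=(16bM)^2$, and choose $d\in(0,1/8)$ so small that
\begin{equation}\label{eq:d}
(3M/d)\,C_0(4d)^{1+c}\le M^{-1-3c}.
\end{equation}
Let $\cR$ be $q$-separated, and let $L_0$ be a large constant depending on $\cR$. Let $\mathbf E(\theta,s)$ be the statement that for every $\varphi$ with $|\varphi'(i)|=s$,
\[
\P\big[\text{there is a $\theta$-arm across $\A_0(1,M)$ inside }\{\Im u\ge d,\ \delta_\varphi\ge L_0\}\big]\le M^{-1-3c}.
\]

\begin{lemma}\label{lem:iterate}
There is $K=K(M,d)\ge1$ such that the following holds for $L_0\le L\le S\le\infty$. If $\mathbf E(\theta,s)$ holds for all finite $s\in[L/K,KS]$, then $\mathbf A(\theta;L,S)$ holds.
\end{lemma}
\begin{proof}
All arms in this proof are inside $\{L\le\delta_\varphi\le S\}$. It is enough to prove the bound for arms which also stay above an arbitrary fixed height $y_0>0$. The bound is then trivial for $R<y_0$. We assume it for outer radii at most $R/2$ and prove it for $R$.

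Let $\ell\le R$, and let $E_\ell$ be the event that there is an arm $\gamma$ across $\A_x(\ell/2,2M\ell)$. We claim that
\begin{equation}\label{eq:onescale}
\P[E_\ell]\le2M^{-1-3c}.
\end{equation}
Suppose first that the arm across $\A_x(\ell,M\ell)$ contained in $\gamma$ stays above height $d\ell$. By Koebe's theorem this is possible only if $\ell|\varphi'(x+i\ell)|\in[L/K,KS]$, for a suitable $K$. The hypothesis, applied to $\varphi(x+\ell\,\cdot)$, bounds the probability of this case by $M^{-1-3c}$.

Otherwise $\gamma$ has a point in $\A_x(\ell,M\ell)$ below height $d\ell$. Let $u$ be the lowest point of $\gamma$ on the vertical line through that point. The vertical segment from $\R$ to $u$, followed by the rest of $\gamma$, is an arc. By (P), its standard framing agrees with that of $\gamma$. Hence $\gamma$ contains an arm across $\A_{x'}(2d\ell,\ell/2)$ for one of at most $3M/d$ points $x'\in x+d\ell\mathbb Z$. The induction hypothesis and \eqref{eq:d} bound the probability of this case by $M^{-1-3c}$. This proves \eqref{eq:onescale}.

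An arm across $\A_x(r,R)$ implies $E_{\ell_j}$ for $\ell_j=4r(16bM)^j$ and $0\le j<m$, where $m=\lfloor\log(R/r)/\log(16bM)\rfloor$. If $L_0$ is large, Koebe's theorem shows that $E_{\ell_j}$ depends on $g$ only in $\A_x(\ell_j/4,4M\ell_j)$. It also shows that these events depend on $N$ in mutually distant sets. By Lemma \ref{lem:gauss}(i), \eqref{eq:holder} and \eqref{eq:M}, their intersection has probability at most $(16bM)^{-(1+c)m}\le C_0(r/R)^{1+c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arm}]
We claim that there is $n\ge4$ such that for all $\theta\ge\theta_0$ and $s\ge n^2$,
\begin{equation}\label{eq:step}
\mathbf E(\theta,s')\text{ for all }s'\in[s/n,s/2]\quad\Longrightarrow\quad\mathbf E(\theta-1/n,s).
\end{equation}
If not, take a counterexample $(\theta_n,s_n,\varphi_n)$ for each $n$. For large $n$, Lemma \ref{lem:iterate} gives $\mathbf A(\theta_n;Ks_n/n,s_n/(2K))$. Proposition \ref{prop:key} and \eqref{eq:M} then give a contradiction. Fix $n$ as in \eqref{eq:step}.

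Next, $\mathbf E(\theta_1,s)$ holds for all $s\le n^2$ if $\theta_1$ is large enough. Indeed, an arm starts with $w\ge-\pi$. It therefore forces $\Theta_\varphi>\theta_1-\pi$ somewhere in $\A_0(1,M)\cap\{\Im u\ge d,\delta_\varphi\ge L_0\}$. On this set the two terms involving $\arg\varphi'$ cancel up to a bounded error, by Koebe's theorem. What remains is a regularized GFF on a set of bounded diameter, at points of bounded conformal radius. Its supremum is tight, uniformly in $\varphi$.

We may take $\theta_1=\theta_0+k/n$ with $k$ an integer. Since $\mathbf E(\theta,s)$ becomes weaker as $\theta$ increases, \eqref{eq:step} gives $\mathbf E(\theta_1,s)$ for all $s$. Applying \eqref{eq:step} $k$ more times gives $\mathbf E(\theta_0,s)$ for all $s\ge n^{k+1}$. Now apply Lemma \ref{lem:iterate} with $S=\infty$.
\end{proof}

\section{Convergence of the flow lines}\label{sec:conv}
In this section we prove Theorem \ref{thm:main}. Angles of $C^1$ curves are taken with respect to $\Theta_\eps=h_\eps/\chi$. Flow lines are parametrized by capacity on $[0,\infty)$. We first show that every piece of a flow line is close to some curve which almost solves \eqref{eq:ode}. We then use such curves to confine the true solution.

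\begin{lemma}\label{lem:dense}
Let $\eta=\eta_z^\alpha$ and $\vartheta\in\{0,\pi/2\}$. Almost surely the following holds for every time interval $I$ and every $\zeta>0$. Some flow line of angle $\alpha-\vartheta$ from a rational point hits the left side of $\eta|_I$ before reaching diameter $\zeta$. There it merges with $\eta$ if $\vartheta=0$, and crosses $\eta$ if $\vartheta=\pi/2$.
\end{lemma}
\begin{proof}
Condition on $\eta$ up to a rational time. Almost surely a final piece of its left side borders the unbounded complementary component. Map a real interval onto that piece, and let $x$ be an interior point of the interval. By (F3), we may compute near $x$ with the flat field and $\alpha=0$.

By (F4), with positive probability the line of angle $-\vartheta$ from $x+ir$ hits $\R$ with standard framing before leaving $B_{2r}(x)$. This probability does not depend on $r$. By merging, it changes arbitrarily little if we move the starting point to a nearby point with rational image. By Lemma \ref{lem:gauss}(ii), these events a.s.\ occur for arbitrarily small $r$. Now use (F2).
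\end{proof}

\begin{proposition}\label{prop:shadow}
Fix $z$, $\alpha$, $0<a<b$ and $\theta,\zeta>0$. With probability tending to one as $\eps\to0$, there is a $C^1$ curve within distance $\zeta$ of $\eta^\alpha_z|_{[a,b]}$ whose angles lie in $[\alpha-\theta,\alpha+\theta]$. The same is true with this interval replaced by $(\alpha,\alpha+\theta)$ or by $(\alpha-\theta,\alpha)$.
\end{proposition}
\begin{proof}
Write $\eta=\eta_z^\alpha$ and assume $\theta<\pi/8$. The first assertion does not depend on how $h_\eps$ and $h$ are coupled, as long as $h_\eps\to h$ in probability. To see this, approximate $\eta(h)$ in probability by a finitely valued, a.s.\ continuous function $\eta'(h)$. In every such coupling, $\eta'(h_\eps)=\eta'(h)$ with probability tending to one. By Lemma \ref{lem:dgff} we may therefore assume that $h_\eps$ comes from a regularization to which Theorem \ref{thm:arm} applies with $\theta_0=\theta/2$.

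\emph{Step 1: no escape from the left side.} Call an arc $\eta^\alpha_{z'}|_{[s,t]}$ \emph{free} if it is simple and disjoint from the earlier part of that line. By Lemma \ref{lem:dense} and local injectivity, near each positive time $\eta$ runs along a free arc with $z',s,t$ rational.

Condition on $\eta^\alpha_{z'}|_{[0,t]}$. The left side of a free arc, without its endpoints, is covered by countably many sets $\varphi((-1,1))$. Here $\varphi$ maps $\HH$ conformally into the complement of the stopped line, and maps $[-2,2]$ into that side. Near $[-1,1]$, the transform of $h+\chi\alpha$ is absolutely continuous with respect to the flat field. Apply Theorem \ref{thm:arm} to $\varphi/\eps$, and take a union bound over $O(1/y')$ centers. For each small $y>0$ we obtain
\begin{equation}\label{eq:noescape}
\lim_{y'\to0}\limsup_{\eps\to0}\P\big[\text{for some $x\in[-1,1]$, a $\tfrac\theta2$-arm crosses $\A_x(y',y)$ inside }\{\Im u\ge y'^2\}\big]=0 .
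\end{equation}

\emph{Step 2: a curve in a thin tube.} Pass to the cover given by $\log(\cdot-z)$, where $\eta$ is simple. Let $Q$ be a thin Jordan domain there, chosen as a function of $h$, which $\eta|_{[a,b]}$ cuts into a left and a right part. Map a rectangle conformally onto the left part, with the lower edge going to $\eta|_{[a,b]}$. Let $J$ be a compact interval containing almost all of that edge, but not its endpoints.

Near $J$, this map differs from finitely many of the charts of Step 1 by transition maps which extend across $\R$ by Schwarz reflection. So a vertical crossing of $J\times[y',y]$ which corresponds to a subsolution for $\Theta_\eps+\alpha-\theta/2$ gives an arm as in \eqref{eq:noescape}, with $y'$ and $y$ changed by constant factors. By Lemma \ref{lem:dual}, with probability tending to one the left part of $Q$ contains a supersolution $\sigma^L$ for $\Theta_\eps+\alpha-\theta$. It runs from near $\eta(a)$ to near $\eta(b)$, and is framed like $\eta$. By reflection symmetry, the right part contains a subsolution $\sigma^R$ for $\Theta_\eps+\alpha+\theta$ with the same properties.

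Join the ends of $\sigma^L$ and $\sigma^R$ by short arcs, trimming them if necessary. Their framings match by (P). Let $\psi$ be a Lipschitz function with values in $[-1,1]$, equal to $-1$ on $\sigma^L$ and to $1$ on $\sigma^R$. Lemma \ref{lem:trap}, applied to $\Theta_\eps+\alpha+\theta\psi$, gives a curve $\sigma$ in $Q$ from near $\eta(a)$ to near $\eta(b)$ with angles in $[\alpha-\theta,\alpha+\theta]$.

\emph{Step 3: no backtracking.} By Lemma \ref{lem:dense}, choose finitely many very short pieces of flow lines of angle $\alpha-\pi/2$ which cross $\eta|_{[a,b]}$ at closely spaced times. Apply Step 2 to each of them. If all the tubes are thin enough, the resulting curves cut $Q$ into small consecutive portions. By Lemma \ref{lem:once}, $\sigma$ meets each of these curves at most once. It therefore passes through the portions in order, and is within distance $\zeta$ of $\eta|_{[a,b]}$.

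Finally, $h+\chi\delta$ has the law of $h$ and tends to $h$ as $\delta\to0$. By Lusin's theorem, $\eta_z^{\alpha+\delta}\to\eta^\alpha_z$ in probability, uniformly on $[a,b]$. The last assertion follows by applying the first with $\alpha\pm\delta$ and $\delta/2$ in place of $\alpha$ and $\theta$, and letting $\delta\to0$ after $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
To simplify notation take $z=0$ and $\alpha=0$, and write $\eta$ and $\gamma$ for the two curves. Consider the following event.
\begin{itemize}
\item The lines $\eta_-$ and $\eta_+$ of angle zero from $-3-2i$ and $3-2i$ follow the segments from these points to $i$ within distance $1/10$, and merge near $i$.
\item The line of angle $-\pi/2$ from $-3-i$ follows the segment to $3-i$ within distance $1/10$, crossing $\eta_-$ and $\eta_+$.
\item The lines $\eta_\pm$ and $\eta$ merge before any of them leaves $B_K(0)$, and $\eta_\pm$ avoid $B_{1/K}(0)$ until they leave $B_K(0)$.
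\end{itemize}
By (F2) and (F4), this event has positive probability for large $K$. The germ $\sigma$-algebras of $h$ at $0$ and $\infty$ are trivial \cite[Lemma 2.2]{HS}. So a.s.\ the event, rescaled by $r$, occurs for arbitrarily small and for arbitrarily large dyadic $r$.

Fix such an $r$. By Lemma \ref{lem:dense}, choose very short pieces of lines of angle $-\pi/2$ which cross $\eta$ at closely spaced times $t_1<\dots<t_m$. We take $t_1$ just before $\eta$ leaves $B_{Kr}(0)$, and $t_m$ as large as we like. By Proposition \ref{prop:shadow}, with probability tending to one there are $C^1$ curves as follows, each as close as we like to its model:
\begin{itemize}
\item $\tau_0$ along the base of the triangle and $\tau_1,\dots,\tau_m$ along the short pieces, all with angles within $\pi/8$ of $-\pi/2$;
\item $\sigma_-$ along $\eta_-$ with angles in $(0,\pi/8)$, and $\sigma_+$ along $\eta_+$ with angles in $(-\pi/8,0)$.
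\end{itemize}
Consecutive curves $\tau_j$ are disjoint. By Lemma \ref{lem:once}, each of $\sigma_\pm$ meets each $\tau_j$ exactly once, and the meetings are in order. The curves $\sigma_-$ and $\sigma_+$ do not meet after $\tau_0$. Otherwise $\tau_0$, $\sigma_+$ and the reversal of $\sigma_-$ would form a Jordan curve with all angles in $(-\pi,0)$. Hence $\tau_j,\sigma_+,\tau_{j+1},\sigma_-$ bound a Jordan domain $\Omega_j$.

Suppose that $\tau_j$ runs from $\sigma_-$ to $\sigma_+$, as is the case for $j=0$. Traverse $\partial\Omega_j$ starting along $\tau_j$. Three of its sides have angles in $(-\pi,0)$, so by Lemma \ref{lem:once} the side $\tau_{j+1}$ is traversed backwards. Thus $\tau_{j+1}$ also runs from $\sigma_-$ to $\sigma_+$. The angle increases by $2\pi$ around $\partial\Omega_j$, so the traversal is counterclockwise. It follows that the vector field points into $\Omega_j$ on the first three sides. Every solution in $\Omega_j$ therefore leaves through $\tau_{j+1}$, and enters $\Omega_{j+1}$ if $j+1<m$.

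By considering winding numbers, $B_{r/(2K)}(0)\subset\Omega_0\subset B_{2Kr}(0)$. For $j\ge1$, the domain $\Omega_j$ is small and close to $\eta(t_j)$. So $\gamma$ passes through $\Omega_0,\Omega_1,\dots$ in order. Taking $r$ small, we see that each compact initial segment of $\eta$ is approximated by an initial segment of $\gamma$.

Moreover, $\gamma$ never returns to $\Omega_0$, since it would then cross $\tau_1$ twice. Taking $r$ large, we see that $\gamma$ does not return to $B_{r/(2K)}(0)$ after leaving $B_{2Kr}(0)$. Since $\eta$ is transient, the remaining parts of the two curves are close in the spherical metric.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}
By (F3), we may replace $\theta_n-1/n$ by $\theta_n+1/n$. We rescale $\HH$ so that the half-annulus becomes $\A_0(r,R)$, where $R=rM$ and $r<1$ will be chosen at the end. We keep the notation $\varphi_n$ and $d$ for the rescaled objects. We also replace the flat field by the larger field $g$ with boundary data $-\lambda+A\1_{[-1,1]}$, where $A$ is a large constant. This can only create arms.

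In this section, supersolutions are taken for $\Theta_{\varphi_n}-\theta_n-1/n$, or for its transform to other coordinates. A \emph{barrier} is a left-to-right crosscut of $\HH$, piecewise $C^1$ in $\HH$ and with standard framing, which is a supersolution at all its points of height at least $d$. By Lemma \ref{lem:compare}, there is no arm if a barrier in $B_R(0)$ separates $\overline{B_r(0)}\cap\HH$ from $\infty$.

The hypothesis of the proposition is used only through the next lemma.

\begin{lemma}\label{lem:fence}
Condition on finitely many flow line segments, and let $f$ map $\HH$ conformally onto a complementary component. Suppose that the transformed field has boundary value $-\lambda$ near a compact interval $J$, and that $f(J)\subset\HH$. Then for each $y>0$, with conditional probability tending to one, some horizontal crossing of $J\times(0,y]$ is mapped by $f$ to a supersolution.
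\end{lemma}
\begin{proof}
Enlarge $J$ slightly. By Koebe's theorem, $|\varphi_n'|$ is comparable to $s_n$ near $f(J)$. Since $f$ is continuous up to $J$, we may decrease $y$ so that $\delta_{\varphi_n\circ f}\le as_n$ on $J\times(0,y]$. For fixed $y'>0$ and large $n$, we also have $\delta_{\varphi_n\circ f}\ge L_n$ on $J\times[y',y]$.

A vertical crossing of the latter rectangle which is a subsolution for $\Theta_{\varphi_n\circ f}-\theta_n$ contains a $\theta_n$-arm across one of $O(1/y')$ half-annuli $\A_x(2y',y/2)$. For the flat field this has probability $O(y'^c)$. By (F3), its upper limit as $n\to\infty$ tends to zero with $y'$ for our field as well. Now apply Lemma \ref{lem:dual} to $\Theta_{\varphi_n\circ f}-\theta_n-1/(2n)$.
\end{proof}

\subsection{An exploration with independent steps}
Put $\beta=\pi\chi/2=(1-\kappa/4)\lambda$. By (F1), the left side of a line of angle zero has boundary value $-\lambda$, and the left side of a line of angle $-\pi/2$ has boundary value $-\lambda+\beta$. A \emph{window field} is a GFF on $\HH$ with boundary data $-\lambda+\beta\1_{[0,1]}$.

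\emph{Step $0$.} Run the line of $g$ of angle $-\pi/2$ from $-1$. For large $A$ it does not touch $\R$ again until it stops on $[1,\infty)$. Let $K_0$ be its hull. Let $f_0:\HH\to\HH\setminus K_0$ fix $\infty$ and map $[0,1]$ onto the left side of the line. The transformed field is a window field.

\emph{Step $j\ge1$.} In the current window field, run the line $\eta$ of angle zero from $0$, until it hits $[1,\infty)$ or reaches $\partial B_{10}(0)$. In the first case the step is \emph{terminal}: the remaining field is flat, and the exploration ends. In the second case, run a line $\widehat\eta$ of angle $-\pi/2$ from the tip of $\eta$ until it stops, which happens on $(0,\infty)$. Let $K_j$ be the hull of the step. For a nonterminal step, let $f_j:\HH\to\HH\setminus K_j$ fix $\infty$ and map $[0,1]$ onto the left side of $\widehat\eta$ together with what remains of $[0,1]$. The transformed field is again a window field.

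Let $\cF_j$ be generated by the curves of steps $0,\dots,j$ and the field on their hulls. Put $F_j=f_0\circ\dots\circ f_j$, so that $F_{j-1}$ takes the coordinates of step $j$ to the original ones. Let $Y_j=1+\sup_{u\in K_j}|u|$ and $\xi_j=f_j'(\infty)$, with $\xi_j=0$ for a terminal step. The pairs $(\xi_j,Y_j)$, $j\ge1$, are i.i.d.\ until the exploration ends. By (F4), it ends after a geometric number of steps.

By (F1), none of these curves touches the boundary to the left of its starting point. In the original coordinates, the left sides of the lines $\eta$ thus join into a boundary arc with value $-\lambda$. This arc starts at $-1$, and it lies in $\HH$ until the end of the terminal step. We have $|f_j(u)-\xi_ju|\le CY_j$ and $\xi_j\le CY_j$ \cite[Section 3.4]{Law}. Hence everything explored up to step $k$ lies within distance
\begin{equation}\label{eq:radius}
C\sum_{j=0}^k\xi_0\cdots\xi_{j-1}Y_j
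\end{equation}
of the origin.

\begin{lemma}\label{lem:moments}
Each step ends in finite time, and $\E[\xi_1]\le1$. There is $p_0=p_0(\kappa)>1$ such that $\E[Y_1^{p_0}]<\infty$, and $\E[Y_0^{p_0}]<\infty$ for every large $A$.
\end{lemma}
\begin{proof}
During a step, let $b_t$ be the boundary data after applying the Loewner map, and put $X_t=\int_\R(b_t+\lambda)$. The function $b_t$ jumps by $2\lambda$ at the driving point $W_t$, and by $\lambda\rho_k$ at a force point $V^k_t$ of weight $\rho_k$. By the SLE$_\kappa(\underline\rho)$ equation,
\[
dX_t=-2\lambda\,dW_t-\lambda\sum_k\rho_k\,dV_t^k=-2\pi\,dB_t .
\]
Since $X\ge0$, the step ends in finite time. In step $1$, $X$ starts at $\beta$ and ends at $\beta\xi_1$. Hence $\E[\xi_1]\le1$.

While $\widehat\eta$ is being drawn, $b_t+\lambda$ is supported on an interval whose length $S_t$ is increasing. On this interval it takes values in $[\beta,3\lambda]$. So $X\ge c_*\overline X$, where $c_*=\beta/(3\lambda)$ and $\overline X$ is the running maximum since the start of $\widehat\eta$. For $1<p_0<1/(1-c_*)$, the Az\'ema-Yor local martingale \cite{AY} satisfies
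\[
\overline X^{\,p_0}-p_0\overline X^{\,p_0-1}(\overline X-X)\ \ge\ \big(1-p_0(1-c_*)\big)\overline X^{\,p_0}.
\]
Its initial value is bounded. Hence $\overline X$, and with it the final value $S$ of $S_t$, has a finite moment of order $p_0$. Since $Y_1\le C(1+S)$, the same is true of $Y_1$.

In step $0$ the image of $[-1,1]$ has length at most $2$, so $\beta S_t\le X_t\le3\lambda S_t+2A$. The same argument applies to $X+2A$, with the same $c_*$.
\end{proof}

\begin{lemma}\label{lem:avoid}
For every $m\ge1$ there are $A$ and $C$ such that, for all $r<1$, the line of step $0$ meets $\overline{B_r(0)}$ with probability at most $Cr^m$.
\end{lemma}
\begin{proof}
Apply $u\mapsto(1+u)/(1-u)$, which sends $-1,0,1$ to $0,1,\infty$. By \cite{SW}, the line becomes an SLE$_\kappa(\underline\rho)$ from $0$. On the right it has a single force point $V^+$, started at $0^+$, of weight $\rho=(A-\beta)/\lambda-2$. On the left its total weights are $\beta/\lambda$ and $\kappa-4+\beta/\lambda$, which are less than one. So the left force points contribute at most $1/(W-V^-)$ to the drift of $W$, where $V^-$ is the image of $0^-$.

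Let $\phi_t$ be the Loewner maps, and put
\[
x=\phi_t(1),\quad D=x-W,\quad \Upsilon=\frac{x-V^+}{\phi_t'(1)},\quad P=\frac{x-V^+}{D},\quad P^-=\frac{x-V^+}{x-V^-}.
\]
Both $P$ and $P^-$ lie in $[0,1]$. It\^o's formula gives $d\log\Upsilon=-\frac{2P}{D^2(1-P)}dt$ and $d\langle P\rangle=\kappa P^2D^{-2}dt$. The drift of $P$ is at most
\[
\frac P{D^2}\Big(\kappa-2-\frac{\rho+2}{1-P}+\frac D{W-V^-}\Big),
\]
and $dP^-\le-\frac{2PD}{(x-V^-)^2(W-V^-)}dt$. If $W-V^-\le D$, the contribution of the last term in the bracket is cancelled by $2\,dP^-$. Otherwise that term is at most one. Hence $\Upsilon^{-m}e^{P+2P^-}$ is a supermartingale if $\rho\ge2m+3$. It starts at $e^3$. By Koebe's theorem, $\Upsilon$ is at most four times the distance from $1$ to the curve. The maximal inequality finishes the proof.
\end{proof}

\subsection{Blocked steps}
If we waited for the terminal step to build a barrier, Lemma \ref{lem:moments} would only give the exponent $1$. We now show that at each step there is a chance to close off a barrier early.

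Consider a nonterminal step $j\ge1$ in which $\eta$ meets $\overline{B_{1/2}(i)}$. Let $J\subset(-\infty,0)$ be the smallest interval whose image under $f_j$ contains the left side of $\eta\cap\overline{B_{1/2}(i)}$. For $y>0$, let $U_j$ be the interior of $K_j\cup f_j(J\times(0,2y))$. Put $\psi_n=\varphi_n\circ F_{j-1}$. The step is \emph{blocked} if there is an arc $\sigma$ in $U_j$, from a point of $f_j(J\times\{y\})$ to a point of $(1,\infty)$, with standard framing and with the following two properties at each of its points $u$ with $\Im F_{j-1}(u)\ge d$:
\begin{itemize}
\item $\sigma$ is a supersolution at $u$;
\item $\psi_n(u)$ is at distance at least $\sqrt{s_n}$ from the complement of $\psi_n(U_j)$.
\end{itemize}
Let $\mathcal B_j$ be this event. It depends on $n$ and $y$.

\begin{lemma}\label{lem:gain}
There is $c_1=c_1(\kappa,\theta_0)>0$ such that, a.s.\ on the event that step $j\ge1$ takes place,
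\[
\liminf_{y\to0}\liminf_{n\to\infty}\E\big[(\xi_j\wedge1)^2\1_{\mathcal B_j}\,\big|\,\cF_{j-1}\big]\ge c_1 .
\]
\end{lemma}
\begin{proof}
We condition on $\cF_{j-1}$ throughout.

\emph{Step 1: a symmetric square.} Let $z_n$ be a vertex of $\Lambda$ nearest to $\psi_n(i)$, or $\psi_n(i)$ itself if there is no lattice. Put
\[
T_n(v)=z_n+10^{-3}|\psi_n'(i)|e^{i\pi/4}v,\qquad \omega_n=\psi_n^{-1}\circ T_n .
\]
By Koebe's theorem, for large $n$ the maps $\omega_n:B_{20}(0)\to B_{1/4}(i)$ belong to a universal compact family. Take $|\arg\omega_n'(0)|\le\pi$, and let $\widehat g$ be the window field transformed by $\omega_n$. In the coordinate $v$ the direction field is
\[
\widehat\Theta=\chi^{-1}\cR[\widehat g\circ T_n^{-1}]\circ T_n .
\]
The regularization is symmetric under $v\mapsto i\bar v$, which exchanges the two coordinate axes.

Fix $\alpha=\min(\theta_0,1)/2$. On $B_{10}(0)$, the law of $\widehat g$ is mutually absolutely continuous, uniformly in $n$ and in the conditioning, with the law of $g^0+\chi(\alpha-\pi/4)$. Here $g^0$ is a zero boundary GFF on $B_{20}(0)$. We first work under the latter law. It is invariant under reflecting $g^0$ and $N$ and changing their signs. This operation sends a direction $w$ to $-\pi/2-w$, and acts in the same way on $\widehat\Theta-\alpha$. It therefore exchanges vertical crossings with $w\le\widehat\Theta-\alpha$ and horizontal crossings with $w\ge\widehat\Theta-\alpha$. It also exchanges flow lines of angles $0$ and $-2\alpha$.

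Let $G$ be the event that the lines of angle zero from $v_\pm=\pm\frac12-3i$ follow the vertical segments up to height $3$ within distance $1/10$, and that their natural framings are those of vertical crossings. Its mirror image $G^*$ asks for two horizontal lines of angle $-2\alpha$. Since $0<2\alpha<\pi$, these can cross the vertical lines from left to right. So $\P[G\cap G^*]>0$, by (F2) and (F4).

Apply Lemma \ref{lem:dual} to $\widehat\Theta-\alpha$ on $[-1,1]^2$, with $\delta=1/10$. The symmetry exchanges its two alternatives and preserves $G\cap G^*$. Hence, with probability at least $\frac12\P[G\cap G^*]$, the event $G$ occurs and
\begin{equation}\label{eq:cross}
[-\tfrac9{10},1]\times[-1,1]\text{ has a horizontal crossing $\sigma_0$ with }w\ge\widehat\Theta-\alpha .
\end{equation}
Since $\alpha<\theta_0$, the crossing $\sigma_0$ is a supersolution. Under the true law, this event has probability at least some $c_2=c_2(\kappa,\theta_0)>0$.

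\emph{Step 2: connecting the square to the exploration.} By compactness, it is enough to treat those $n$ for which $\omega_n$ lies in a small neighborhood of a fixed map $\omega$. Let $\eta_\pm$ be the lines of angle zero from $\omega(v_\pm)$. Let $G'$ be defined like $G$ for these lines, in the coordinate given by $\omega$, with height $5/2$ and distance $1/5$. Let $H_n$ be the intersection of $G'$ with \eqref{eq:cross}. If the neighborhood is small, the lines $\eta_\pm$ merge almost at once with the lines from $\omega_n(v_\pm)$, except with probability $c_2/2$. So $\P[H_n]\ge c_2/2$.

Let $\mathcal G$ be generated by the two stopped lines $\eta_\pm$ and the field on $\mathcal S=\omega([-\frac32,\frac32]^2)$. The event $H_n$ is determined by $\mathcal G$ and $N$. Let $H$ be the event that $G'$ occurs and the following hold.
\begin{itemize}
\item The line $\eta$ merges into the left side of $\eta_-$ near $\omega(-\frac12-2i)$, and afterwards reaches $\partial B_{10}(0)$. It meets $\mathcal S$ only along the stopped line $\eta_-$.
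\item The line $\eta_+$ continues, without touching $\eta$, $\mathcal S$ or itself, and ends on $(1,\infty)$ with standard framing.
\item The line $\widehat\eta$ avoids $\eta_+$ and $\overline{B_{1/2}(i)}$, and ends to the right of $\eta_+$.
\end{itemize}
We claim that $\P[H\,|\,\mathcal G]>0$ a.s.\ on $G'$. This follows by applying (F4) to the three curves in turn. We first lead $\eta$ around the connected set $\mathcal S\cup\eta_-\cup\eta_+$ as many times as is needed for its framing to agree with that of $\eta_-$. The tips of $\eta_-$ and $\eta_+$ can then be joined to $\partial B_{10}(0)$ and to $(1,\infty)$ by disjoint arcs. By (P), $\eta_+$ arrives with standard framing. Finally, the total weight for $\widehat\eta$ on $(1,\infty)$ is $-2-\beta/\lambda>\kappa/2-4$, so $\widehat\eta$ can hit this interval.

On $H$ we have $\xi_j>0$. Thus $\E[(\xi_j\wedge1)^2\1_H\,|\,\mathcal G]$ is a random variable which does not depend on $n$ and is positive on $G'$. It follows that $\E[(\xi_j\wedge1)^2\1_{H\cap H_n}]\ge c_1$, with $c_1>0$ depending only on $\kappa$ and $\theta_0$.

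\emph{Step 3: constructing $\sigma$.} It remains to show that $\P[(H\cap H_n)\setminus\mathcal B_j]$ tends to zero as $n\to\infty$ and then $y\to0$. Apply Lemma \ref{lem:fence}, conditioning on the earlier steps and on $\eta_+$. On $H$, with probability tending to one, we get a supersolution $\sigma_+$ very close to the left side of $\eta_+$. It runs from a point before $\mathcal S$ to a point very near the end of $\eta_+$. Extend it to $\R$ inside $K_j$ by a piece whose original height is less than $d$.

The crossing $\omega_n(\sigma_0)$ starts outside $K_j$, to the left of $\eta$, and it meets $\sigma_+$. Follow it until it first does so, and then follow $\sigma_+$. Apply (P) in the union of the rectangle in \eqref{eq:cross} with a tube around $\eta_+$, comparing with a horizontal segment followed by $\eta_+$. This shows that the standard framing of our arc extends the framings of both its pieces.

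Let $\sigma$ be the part of this arc after its last visit to $f_j(\R+iy)$. If $y$ is small, $\sigma$ starts on $f_j(J\times\{y\})$. Moreover, its points of original height at least $d$ lie in a compact subset of $U_j$ which does not depend on $n$. So $\mathcal B_j$ occurs when $n$ is large.
\end{proof}

\subsection{Conclusion of the proof}
By Lemma \ref{lem:moments}, we can choose $p\in(1,\min(p_0,2))$ with
\[
\mu:=\E[\xi_1^p]-c_1/2<1 .
\]
This choice does not depend on $A$. Put $\mathcal B_0=\emptyset$. We claim that for each $j\ge1$,
\begin{equation}\label{eq:product}
\limsup_{y\to0}\limsup_{n\to\infty}\E\Big[Y_j^p\prod_{i<j}\xi_i^p\1_{\mathcal B_i^c}\Big]\le\E[\xi_0^p]\,\E[Y_1^p]\,\mu^{j-1}.
\end{equation}
The integrand is dominated by $Y_j^p\prod_{i<j}\xi_i^p$, which is integrable and does not depend on $n$ or $y$. We may therefore discard events of vanishing probability.

We first integrate out $N$. Later curves do not touch the left side of an earlier line $\eta$, so the sets $F_{i-1}(U_i)$ are disjoint for small $y$. Given $g$, the events $\mathcal B_i$ then depend on $N$ in sets at mutual distance of order at least $\sqrt{s_n}$. Put $\pi_i=\P[\mathcal B_i\,|\,g]$. For large $n$, \eqref{eq:holder} with $q=2$ gives
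\[
\P\Big[\bigcap_{i<j}\mathcal B_i^c\,\Big|\,g\Big]\le\prod_{i<j}(1-\pi_i)^{1/2}\le\prod_{i<j}(1-\pi_i/2).
\]

Put $\Pi_i=Y_j^p\prod_{i<l<j}\xi_l^p(1-\pi_l/2)$. Given $\cF_i$, the variable $\pi_i$ depends on the new window field only in $J\times(0,2y)$. The later steps a.s.\ stay at positive distance from $J$. So, outside an event of arbitrarily small probability, $\Pi_i$ depends on that field only outside a fixed neighborhood of $J$. By Lemma \ref{lem:gauss}(ii) and truncation, $\pi_i$ and $\Pi_i$ are asymptotically uncorrelated given $\cF_i$ as $y\to0$, uniformly in $n$. Since $\xi^p\ge(\xi\wedge1)^2$, Lemma \ref{lem:gain} shows that $\E[\xi_i^p(1-\pi_i/2)\,|\,\cF_{i-1}]$ is asymptotically at most $\mu$. Downward induction on $i$ now shows that $\E[\Pi_i\,|\,\cF_i]$ is asymptotically at most $\mu^{j-1-i}\E[Y_1^p]$. This proves \eqref{eq:product}.

Let $k$ be the first step which is terminal or blocked, and let $Z$ be the sum \eqref{eq:radius} for this $k$. The total number of steps does not depend on $n$ or $y$, and it is a.s.\ finite. We may thus truncate the sum at a fixed index. Minkowski's inequality, Markov's inequality and \eqref{eq:product} then give
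\begin{equation}\label{eq:tail}
\limsup_{y\to0}\limsup_{n\to\infty}\P[Z+1\ge R]\le C_AR^{-p},
\end{equation}
where $C_A$ depends only on $A$, $\kappa$ and $\theta_0$.

We next check that, with probability tending to one, $B_{Z+1}(0)$ contains a barrier which surrounds the interior of $K_0$. Apply Lemma \ref{lem:fence} after each step. After step $k$ it gives a supersolution along the joined left sides of the lines $\eta$, which we take below height $y/2$ in the uniformizing coordinate. It starts as near to $-1$ as we like, and we extend it to $-1$ below height $d$.

If step $k$ is terminal, we extend the other end to $\R$ in the same way and obtain a barrier. If step $k$ is blocked, we let the supersolution run past the whole of $J$. The arc $\sigma$ crosses $f_k(J\times(0,y])$ from top to bottom, so the two curves meet. Follow the first until it meets $\sigma$, and then follow $\sigma$. The result is a left-to-right crosscut. The first piece has the standard framing of an arc starting on $\R$, and the second has that of an arc ending on $\R$. Both are therefore restrictions of the standard framing of the crosscut, which is thus a barrier.

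If the line of step $0$ avoids $\overline{B_r(0)}$ and $Z+1<R$, this barrier rules out an arm. By Lemma \ref{lem:avoid} and \eqref{eq:tail}, the upper limit in Proposition \ref{prop:key} is at most
\[
Cr^m+C_A(rM)^{-p}.
\]
Choose $m$ so large that $p(1-2/m)>1$, and then choose $A$ by Lemma \ref{lem:avoid}. Taking $r=M^{-2/m}$ proves the proposition, with $1+4c=p(1-2/m)$. \qed

\begin{thebibliography}{KMSW}
\bibitem[AG]{AG} M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63, 1991.
\bibitem[AY]{AY} J. Az\'ema and M. Yor. Une solution simple au probl\`eme de Skorokhod. \emph{S\'eminaire de Probabilit\'es XIII}, 1979.
\bibitem[BLR]{BLR} N. Berestycki, B. Laslier and G. Ray. Dimers and imaginary geometry. \emph{Ann. Probab.} 48, 2020.
\bibitem[CDP]{CDP} W.-K. Chen, N. Dafnis and G. Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280, 2015.
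\bibitem[Dub]{Dub} J. Dub\'edat. SLE and the free field: partition functions and couplings. \emph{J. Amer. Math. Soc.} 22, 2009.
\bibitem[GM]{GM} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.
\bibitem[GRS]{GRS} F. Guerra, L. Rosen and B. Simon. The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics. \emph{Ann. of Math.} 101, 1975.
\bibitem[HS]{HS} N. Holden and X. Sun. SLE as a mating of trees in Euclidean geometry. \emph{Comm. Math. Phys.} 364, 2018. arXiv:1610.05272.
\bibitem[IG1]{IG1} J. Miller and S. Sheffield. Imaginary geometry I: interacting SLEs. \emph{Probab. Theory Related Fields} 164, 2016.
\bibitem[IG4]{IG4} J. Miller and S. Sheffield. Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees. \emph{Probab. Theory Related Fields} 169, 2017.
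\bibitem[KMSW]{KMSW} R. Kenyon, J. Miller, S. Sheffield and D. Wilson. Six-vertex model and Schramm-Loewner evolution. \emph{Phys. Rev. E} 95, 2017.
\bibitem[Law]{Law} G. Lawler. \emph{Conformally invariant processes in the plane}. Amer. Math. Soc., 2005.
\bibitem[LSW]{LSW} G. Lawler, O. Schramm and W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.} 32, 2004.
\bibitem[Mil]{Mil} J. Miller. Universality for SLE(4). arXiv:1010.1356.
\bibitem[MW]{MW} J. Miller and H. Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167, 2017.
\bibitem[OAI]{OAI} OpenAI. Uniform real Lipschitz surfaces on the triangular lattice. Preprint, 2026.
\bibitem[Sch]{Sch} O. Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. \emph{Israel J. Math.} 118, 2000.
\bibitem[She]{She} S. Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.} 44, 2016.
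\bibitem[SS09]{SS09} O. Schramm and S. Sheffield. Contour lines of the two-dimensional discrete Gaussian free field. \emph{Acta Math.} 202, 2009.
\bibitem[SS13]{SS13} O. Schramm and S. Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157, 2013.
\bibitem[SW]{SW} O. Schramm and D. Wilson. SLE coordinate changes. \emph{New York J. Math.} 11, 2005.
\end{thebibliography}

\end{document}
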